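\documentclass[oneside,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\GL}{\mathrm{GL}}
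\newcommand{\JH}{\mathrm{JH}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\semis}{\mathrm{ss}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\sbar}{\overline{\sigma}}
\newcommand{\tld}[1]{\widetilde{#1}}
\newcommand{\ovl}[1]{\overline{#1}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}

\title{Serre weights and characteristic cycles of Schubert varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\tau$ be a generic tame inertial type for $\GL_n$ over an unramified extension of $\Qp$.
For every shape in the double coset $Wt_\eta W$, whatever its colength, we identify the potentially crystalline deformation ring of type $(\eta,\tau)$ with a completed local ring of a twisted conormal variety of a Schubert variety.
It follows that generic Breuil--M\'ezard cycles are, near their extremal points, characteristic cycles of mod $p$ intersection cohomology complexes.
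We deduce that for every $n\geq 8$ there are generic automorphic mod $p$ Galois representations with modular Serre weights that are not geometric.
For large $n$ this happens at a general point of almost every generic component of the Emerton--Gee stack, and the number of such weights is at least exponential in $n$.
\end{abstract}
\maketitle

\section{Introduction}

The irreducible components $\cC_\sigma$ of the reduced Emerton--Gee stack are indexed by Serre weights.
A local mod $p$ Galois representation $\rhobar$ therefore has a set $W^g(\rhobar)=\{\sigma\mid\rhobar\in\cC_\sigma\}$ of \emph{geometric weights}.
The weight part of Serre's conjecture predicts that $\sigma$ is modular exactly when $\rhobar$ lies on the Breuil--M\'ezard cycle $\cZ_\sigma$ \cite{GK,EGstack,MLM}.
In the generic cases settled so far for $\GL_n$, the modular weights turn out to be the geometric ones.
These cases are $n\leq 3$ (see \cite{GL3Wild}), semisimple $\rhobar$ \cite{MLM}, and weights of defect at most one \cite{OBW,CL1}.
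To decide whether the two sets always agree one needs the multiplicities in the special fibers of deformation rings whose shape is far from having maximal length.
For general $n$, these rings were computed in colength one by Le, Le Hung, Morra, Park and Qian \cite{CL1}.

We compute them for a family of shapes of unbounded colength, and find that the two sets of weights differ for all $n\geq 8$.

\subsection{The main results}

In the introduction the local field is $\Qp$.
Let $B$ and $B^-$ be the upper and lower triangular Borel subgroups of $\GL_n$, with unipotent radicals $U$ and $U^-$.
Put $W=S_n$ and $\eta=(n-1,\dots,1,0)$.
For $w\in W$ and a regular diagonal matrix $\bb$ over the coefficient ring $\cO$, let $Y_w(\bb)$ be the Zariski closure, over $\cO$, of the subvariety
\[
\big\{(u\,p\bb\,u^{-1},\,uwB)\mid u\in U^-\big\}
\]
of the generic fiber of $\mathrm{Lie}(B^-)\times\GL_n/B$.

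\begin{thm}[Theorem \ref{thm:rings}]\label{thm:intro:rings}
Let $\tau$ be an $8n$-generic tame inertial type, and suppose that $\rhobar$ has shape $w^{-1}t_\eta y$ with respect to $\tau$, where $w,y\in W$.
Then, up to formal variables, $R^{\eta,\tau}_{\rhobar}$ is a completed local ring of $Y_w(\bb)$, for a matrix $\bb$ determined by $\tau$ and $w$.
It is a domain if $\rhobar$ is semisimple.
\end{thm}

The colength of this shape is $\ell(y)-\ell(w)$, which takes every value from $0$ to $\binom n2$.

Let $\IC_w$ be the intersection cohomology complex, with coefficients in $\F_p$, of the complex Schubert variety $\ovl{B^-wB/B}$.
Its characteristic cycle is defined over $\Z$.
Let $m_{w,z}$ be the multiplicity of the conormal variety of $B^-zB/B$ in the reduction of this cycle modulo $p$.
If $p$ is large in terms of $n$, then $m_{w,z}$ is the classical microlocal multiplicity.

To a generic lowest alcove presentation $(s,\mu)$ we attach in \eqref{eq:family} Serre weights $\sigma_w$ and semisimple representations $\rhobar_w$, for $w\in W$, such that $\sigma_w$ is an extremal weight of $\rhobar_w$.
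Every $9n$-deep Serre weight is one of the $\sigma_w$, and $s$ may be prescribed arbitrarily.

\begin{thm}[Theorem \ref{thm:BM}]\label{thm:intro:BM}
Let $(\cZ_\sigma)_\sigma$ be effective cycles satisfying the Breuil--M\'ezard equations in weight $\eta$ for the tame types near $(s,\mu)$, such as those constructed in \cite{MLM}.
Then
\[
\cZ_{\sigma_w}=\sum_{z\in W}m_{w,z}\,\cC_{\sigma_z}+\cZ',
\]
where $\cZ'$ is effective and its support contains none of the $\rhobar_y$.
\end{thm}

Kashiwara and Saito \cite{KS} found a reducible characteristic cycle for $\GL_8$.
Thus there are reducible generic Breuil--M\'ezard cycles for all $n\geq8$.
The proportion of restricted alcoves for which they are reducible tends to $1$ as $n\to\infty$ (Corollary \ref{cor:reducible}).

\begin{rmk}
\begin{enumerate}
\item
Reducibility was expected in \cite[Remark 1.5.11]{MLM}, and by Feng and Le Hung \cite{FLH}, who construct Breuil--M\'ezard cycles from microlocal supports on an affine Springer fiber.
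Le Hung and Lin have computed these cycles for groups of low rank (see \cite{GSp4}).
We know of no earlier proof of reducibility for generic weights of $\GL_n$.
\item
The schemes $Y_w(\bb)$ are fibers of the varieties studied by Bezrukavnikov and Riche \cite{BR}.
Breuil, Hellmann and Schraen \cite{BHS} showed that the same varieties model the trianguline variety, and identified the locally analytic Breuil--M\'ezard cycles with characteristic cycles.
The two theorems above are mod $p$ counterparts of their results, with Soergel's modular category $\mathcal O$ \cite{Soergel} in place of the usual one.
\item
The proof of Theorem \ref{thm:intro:rings} begins, like the computation in \cite{CL1}, by making the universal Frobenius matrix triangular.
We then retain only the residue of the monodromy connection and the flag preserved by it, which avoids any elimination of variables.
\item
Theorem \ref{thm:intro:BM} does not determine $\cZ'$, so it falls short of a formula for all Breuil--M\'ezard multiplicities.
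Our genericity bounds have not been optimized and are stronger than those of \cite{CL1}.
\end{enumerate}
\end{rmk}

\subsection{Global applications}

The cycles of \cite{MLM} are constructed under an inexplicit genericity condition.
The next two results do not use them.
They concern definite unitary groups and representations $\rbar$ which are unramified outside $p$ and satisfy the Taylor--Wiles conditions listed in \S\ref{subsec:patching}.
We write $W(\rbar)$ for the set of modular weights at minimal level and $\rbar_p$ for the collection of restrictions of $\rbar$ at the places above $p$.
All indices are now tuples, with one entry for each such place.

\begin{thm}[Theorem \ref{thm:global}]\label{thm:intro:global}
Suppose that $\rbar_p^{\semis}=\rhobar_y$ for some $y$, and that $W(\rbar)$ contains an extremal weight.
Then $\sigma_w\in W(\rbar)$ if and only if $\sigma_z\in W^g(\rbar_p)$ for some $z$ with $m_{w,z}>0$.
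\end{thm}

There is no assumption on the wild ramification of $\rbar_p$.
If $\rbar_p$ is $9n$-generic, then every choice of $y$ determines a pair $(s,\mu)$ with $\rbar_p^{\semis}=\rhobar_y$.

\begin{thm}[Theorem \ref{thm:nongeom}]\label{thm:intro:nongeom}
Let $n\geq8$.
There is a restricted alcove such that every $9n$-deep Serre weight $\sigma$ in it has the following property.
Each $\rhobar$ in a dense open substack of $\cC_\sigma$ is the restriction, at all places above $p$, of an automorphic $\rbar$ with
\[
\#W^g(\rbar_p)=1\qquad\text{and}\qquad W^g(\rbar_p)\subsetneq W(\rbar).
\]
As $n\to\infty$ this holds, with $\#W(\rbar)\geq 2^{n/9!}$, for a proportion of the restricted alcoves tending to $1$.
\end{thm}

So no genericity condition makes $W(\rbar)=W^g(\rbar_p)$ true in general.
Example \ref{ex:eight} gives explicit weights for $n=8$ and $p\geq587$.

\subsection{Notation}

We use the conventions of \cite{MLM,CL1}, and $n\geq2$.
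Let $E/\Qp$ be a sufficiently large finite extension, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$.
Let $K/\Qp$ be unramified of degree $f$, let $\cJ$ be the set of its embeddings into $E$, and let $K_\infty$ be obtained by adjoining a compatible system of $p$-power roots of $-p$.

We write $T$ for the diagonal torus, $\fb$ and $\fb^-$ for the Lie algebras of $B$ and $B^-$, $\cB=\GL_n/B$, and $d=\binom n2$.
Elements of $W$ are viewed as permutation matrices.
Let $W_a\subset\tld W=\Z^n\rtimes W$ be the affine and extended affine Weyl groups.
The $p$-dot action is $t_\nu w\cdot\lambda=p\nu+w(\lambda+\eta)-\eta$.
The symbol $\leq$ denotes the Bruhat order on group elements and the dominance order on weights.
A weight $\mu$ is \emph{$m$-deep} if $m<\langle\mu+\eta,\alpha^\vee\rangle<p-m$ for all positive roots $\alpha$.

These notations extend componentwise to $\cJ$-tuples.
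Multiplicities indexed by tuples are products; for instance $m_{w,z}=\prod_jm_{w_j,z_j}$.

\section{Preliminaries}

\subsection{Schubert varieties and characteristic cycles}\label{subsec:CC}

For $w\in W$ let $S_w=B^-wB/B$, and let $\cB_w=wU^-B/B$, an affine open neighborhood of $S_w$ in $\cB$.
The cell $S_w$ has codimension $\ell(w)$.
It meets $\cB_y$ if and only if $S_y\subset\ovl{S}_w$, that is, if and only if $w\leq y$.
Let $\Lambda_w\subset T^*\cB_\F$ be the closure of the conormal bundle of $S_w$.

Let $\Delta_w$ and $\IC_w$ be the standard and the simple perverse sheaf on $\cB(\mathbb C)$ attached to $S_w$, with coefficients in $\F$.
The multiplicity $[\Delta_w:\IC_x]$ is positive exactly when $w\leq x$, and is $1$ for $x=w$.
The characteristic cycle $\CC$ is additive, depends only on the Euler characteristics of the stalks, and is effective on perverse sheaves (see \cite{VW} for modular coefficients).
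Let $\mathrm{sp}$ denote specialization of cycles from $T^*\cB_{\Q}$ to $T^*\cB_\F$, and define integers $m_{w,z},c_{w,z}\geq0$ by
\[
\mathrm{sp}\,\CC(\IC_w)=\sum_zm_{w,z}[\Lambda_z],\qquad \mathrm{sp}\,\CC(\Delta_w)=\sum_zc_{w,z}[\Lambda_z].
\]
Then $m_{w,w}=1$, the integer $m_{w,z}$ is at least the corresponding coefficient of $\CC(\IC_w)$, and
\begin{equation}\label{eq:c}
c_{w,z}=\sum_x[\Delta_w:\IC_x]\,m_{x,z}.
\end{equation}

Let $W_L\subset W$ be the product of the symmetric groups of the blocks $\{8i-7,\dots,8i\}$, $1\leq i\leq n/8$.
Write $z\in W$ as $z'z_L$, with $z_L\in W_L$ and $z'$ of minimal length in $zW_L$, and call the components of $z_L$ the \emph{patterns} of $z$.
In one-line notation put
\[
w^\circ=37154826,\qquad z^\circ=78345612,
\]
and let $k(z)$ be the number of patterns of $z$ equal to $z^\circ$.

\begin{lemma}\label{lem:KS}
Let $p>2$.
If $w$ is obtained from $z$ by replacing some patterns $z^\circ$ by $w^\circ$, then $m_{w,z}>0$.
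\end{lemma}
\begin{proof}
Suppose first that $n=8$, and let $w_0$ be the longest element.
Translation by $w_0$ takes $S_{w^\circ}$ and $S_{z^\circ}$ to the $B$-orbits of $62845173$ and $21654387$.
With coefficients in characteristic zero, the conormal variety of the second orbit occurs in the characteristic cycle of the simple perverse sheaf of the first \cite[\S8.3]{KS}, \cite[\S3]{Williamson}.
For $\GL_8$ and $p\neq2$ the $p$-canonical basis is the Kazhdan--Lusztig basis \cite[\S5]{JW}.
By \cite[Theorem 2.2]{AR} the numbers $[\Delta_w:\IC_x]$, and so the cycles $\CC(\IC_w)$, are then the same as in characteristic zero.

In general let $P\supset B$ be the parabolic subgroup whose Levi factor $L$ has Weyl group $W_L$.
The preimage of $B^-z'P/P$ in $\cB$ is the product of an affine space and the flag variety of $L$, compatibly with Schubert cells.
It meets $\ovl S_w$ in an open subset of $\ovl S_w$ containing $S_z$.
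Microlocal multiplicities do not depend on the ambient smooth variety and are multiplicative in products, so the lemma follows from the case $n=8$.
\end{proof}

The patterns of a uniformly distributed $z\in W$ are independent and uniformly distributed.
Hence the proportion of $z$ with $k(z)\geq n/9!$ tends to $1$ as $n\to\infty$.
The same holds with $w^\circ$ in place of $z^\circ$.

\subsection{Tame inertial types and Serre weights}\label{subsec:types}

We use the lowest alcove presentations of \cite[\S\S2.2--2.4]{MLM}.
A pair $(s,\mu)\in W^\cJ\times(\Z^n)^\cJ$ defines a tame inertial type $\tau=\tau(s,\mu+\eta)$, which is \emph{$m$-generic} if $\mu$ is $m$-deep.
We put $\tld w(\tau)=t_{\mu+\eta}s$, and write $\sbar(\tau)$ for the reduction of the associated Deligne--Lusztig representation $\sigma(\tau)$.
A semisimple $\rhobar$ has a presentation $\tld w(\rhobar)$ in the same way, and an arbitrary $\rhobar$ is $m$-generic if $\rhobar^{\semis}$ is.

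For $x\in W$ let $\eta_x$ be the sum of the fundamental weights $(1^i,0^{n-i})$ over the $i$ with $x^{-1}(i)>x^{-1}(i+1)$, and put $\tld x=t_{\eta_x}x$.
The element $\tld x$ takes the lowest alcove to a restricted one, and each restricted alcove arises from $n$ elements $x$.
For $x\in W^\cJ$ and $\omega-\eta$ an $m$-deep weight we have the $m$-deep Serre weight
$F_{(\tld x,\omega)}=F(\pi^{-1}(\tld x)\cdot(\omega-\eta))$, where $\pi$ is the shift by Frobenius.

For $w\in W^\cJ$ define $\tau_w$, $\sigma_w$ and $\rhobar_w$ by
\begin{equation}\label{eq:family}
\tau_w=\tau(sw,\mu+\eta),\qquad
\sigma_w=F_{(\tld w,\ \mu+\eta+s(\eta-\eta_w))},\qquad
\tld w(\rhobar_w)=t_{\mu+\eta}\,s\,t_\eta w.
\end{equation}
Here $\rhobar_w$ stands for any semisimple representation of $G_K$ with this restriction to inertia.

\begin{lemma}\label{lem:JH}
Let $\mu$ be $6n$-deep and $w\in W^\cJ$.
\begin{enumerate}
\item Every constituent of $\sbar(\tau_w)$ has the form $F_{(\tld x,\mu+\eta+s\nu)}$, with $u\nu\leq\eta-\eta_x$ for all $u\in W^\cJ$.
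\item The weights $\sigma_x$ are pairwise distinct, and $[\sbar(\tau_w):\sigma_x]=[\Delta_w:\IC_x]$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $a,a'\in\tld W$ let $\beta(a,a')=[\widehat Z_1(a\cdot0):\widehat L_1(a'\cdot0)]$ be the multiplicity of a simple $G_1T$-module in a baby Verma module.
We use three standard facts \cite[II.9, II.11]{RAGS}:
\begin{itemize}
\item $\beta(t_\nu a,t_\nu a')=\beta(a,a')$;
\item $\beta(t_\eta ua,\tld x)=\beta(t_\eta a,\tld x)$ for $u,x\in W$, because the projective cover of $\widehat L_1(\tld x\cdot0)$ has $W$-invariant character;
\item $\beta(a,a')\neq0$ implies $a'(0)\leq a(0)$, by strong linkage.
\end{itemize}
Jantzen's generic decomposition pattern (\cite{Jantzen}; see \cite[\S10.1]{GHS} and \cite[\S2.3]{MLM}) reads
\[
[\sbar(\tau_w)]=\sum_{x,\nu'}\beta(t_{\eta-\nu'},\tld x)\,[F_{(\tld x,\mu+\eta+sw\nu')}],
\]
and the nonzero terms involve distinct weights.
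Put $\nu=w\nu'$.
For every $u\in W^\cJ$ the coefficient equals
\[
\beta(t_\eta ut_{-\nu}w,\tld x)=\beta(t_\eta w,t_\nu\tld x).
\]
If it is nonzero, the left side shows that $\eta_x\leq\eta-u\nu$.
This proves (1).

For (2) we take $\nu=\eta-\eta_x$ and work at one embedding.
Let $\chi$ denote Weyl characters and $[1]$ the Frobenius twist.
By \cite[II.9.14]{RAGS},
\[
\chi(t_\eta w\cdot0)=\sum_{x,\nu}\beta(t_\eta w,t_\nu\tld x)\ \mathrm{ch}\,L(\tld x\cdot0)\ \chi(\nu)^{[1]}.
\]
In a nonzero term we have $\chi(\nu)=\pm\chi(u\cdot\nu)$ with $u\cdot\nu$ dominant, and $u\cdot\nu\leq u\nu\leq\eta-\eta_x$.
Equality holds throughout only if $u=1$ and $\nu=\eta-\eta_x$.
So only that term involves the simple module $L(t_\eta x\cdot0)=L(\tld x\cdot0)\otimes L(\eta-\eta_x)^{[1]}$.
Therefore $\beta(t_\eta w,t_\eta x)$ is the multiplicity of $L((p-1)\eta+x\eta)$ in the Weyl module of highest weight $(p-1)\eta+w\eta$.

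This is a multiplicity in Soergel's modular category $\mathcal O$.
For $p>n$, Achar and Riche identify that category with perverse sheaves on the flag variety, matching standard objects and simple objects \cite[Theorem 2.4]{AR}.
Their index $w^{-1}w_0$ may be replaced by its inverse $w_0w$ \cite[Remark 2.3]{AR}, and $w_0Bw_0wB/B=S_w$.
Hence $\beta(t_\eta w,t_\eta x)=[\Delta_w:\IC_x]$.
For $w=1$ all these numbers are nonzero, so the $\sigma_x$ are distinct.
\end{proof}

\subsection{Potentially crystalline stacks and affine charts}\label{subsec:charts}

Let $\tau=\tau(s,\mu+\eta)$ be $6n$-generic.
Let $\cX^{\eta,\tau}\subset\cX^{\leq\eta,\tau}$ be the potentially crystalline closed substacks of the Emerton--Gee stack $\cX_n$.
They are $\cO$-flat, and $\cX^{\eta,\tau}$ has relative dimension $fd$ and versal rings $R^{\eta,\tau}_{\rhobar}$.
The point $\rhobar^{\semis}$ lies in the closure of $\rhobar$ \cite{EGstack}.
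We write $q=v+p$, where $v$ is the variable of Breuil--Kisin modules, and we use the following results.
Most of them are collected in \cite[\S2.2]{CL1}.

\begin{enumerate}
\item[(F1)] The reduced special fiber of $\cX^{\eta,\tau}$ is the union of the $\cC_\sigma$ with $\sigma\in\JH(\sbar(\tau))$ \cite[Theorem 7.4.2]{MLM}.

\item[(F2)] Each $\rhobar\in\cX^{\leq\eta,\tau}(\ovl\F)$ has a shape $a\in\tld W^\cJ$, which is $\eta$-admissible; in particular $a(0)\leq\eta$.
If $\rhobar$ is semisimple and $\tld w(\tau)^{-1}\tld w(\rhobar)$ lies in $t_\eta W_a^\cJ$, then this element is the shape \cite[\S5]{MLM}.
Conversely, a semisimple $\rhobar$ with $\tld w(\tau)^{-1}\tld w(\rhobar)=z^{-1}t_\eta z$ for some $z\in W^\cJ$ lies in $\cX^{\eta,\tau}$, and its lifts of type $(\eta,\tau)$ are potentially diagonalizable \cite[\S3.4]{LLL}.

\item[(F3)] Let $a=w^{-1}t_\eta y$ with $w,y\in W^\cJ$.
There is a possibly empty, $\cO$-flat, $p$-adic formal scheme $\Spf R$, denoted $\tld U(a^*,\leq\!\eta,\nabla_{\tau,\infty})$ in \cite[\S7.2]{MLM}, which is a $T^\cJ$-torsor over an open substack of $\cX^{\leq\eta,\tau}$.
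This substack contains all points of shape $a$, and all its points have shape $\geq a$.
The universal Breuil--Kisin module has Frobenius matrices $A^{(j)}\in\Mat_n(R[v])$ which satisfy, with $j$ omitted \cite[\S\S3.2, 5.3]{MLM}:
\begin{enumerate}
\item[(a)] $A|_{v=0}$ is upper triangular;
\item[(b)] every $k\times k$ minor of $A$ is divisible by $q^{k(k-1)/2}$;
\item[(c)] $Aw^{-1}q^{-\eta}y$ has entries in $R[q^{-1}]$, and its constant term lies in $B^-(R)$.
\end{enumerate}
The ring $R$ is topologically generated by the coefficients of the $A^{(j)}$ and of the inverses of the constant terms in (c).
At a point of characteristic zero, the elementary divisors of the $A^{(j)}$ give the Hodge--Tate weights.

\item[(F4)] There are diagonal matrices $\ba^{(j)}$ over $\cO$, depending only on $(s,\mu)$ and congruent to $s_j^{-1}(\mu_j+\eta)$ modulo $\varpi$, such that
\[
q^{n-1}\Big(v\frac{dA}{dv}A^{-1}+A\ba A^{-1}\Big)\in q^{n-2}\Mat_n(R[\![v]\!])+p^n\Mat_n(R[\![v]\!])
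\]
for every $j$ \cite[Proposition 7.1.10 and \S7.3]{MLM}.

\item[(F5)] If $\rhobar$ is the image of an $\ovl\F$-point of $\Spf R$, then the \'etale $\varphi$-module of $\rhobar|_{G_{K_\infty}}$ has Frobenius matrices $A^{(j)}s_j^{-1}v^{\mu_j+\eta}$.
Its isomorphism class does not change if the $A^{(j)}$ are multiplied on the left by elements of $U(\ovl\F)$ \cite[\S5.2]{MLM}.
By genericity it determines $\rhobar$ \cite[\S7.2]{MLM}.
The representations $\rhobar_y$ of \eqref{eq:family} are those given by the matrices $Dy^{-1}v^\eta s^{-1}v^{\mu+\eta}$ with $D\in T^\cJ(\ovl\F)$ \cite[\S5.5]{MLM}.
\end{enumerate}

\section{Twisted conormal varieties}

In this section $w,y\in W$, and $\bb$ is a diagonal matrix over $\cO$ whose entries $b_i$ are distinct modulo $\varpi$.

\subsection{The special fiber}

Let $X\subset\fb^-\times\cB$ be the $\cO$-scheme of pairs $(N,gB)$ with $g^{-1}Ng\in\fb$, and let $\delta=(\delta_1,\dots,\delta_n)$ be the diagonal of $N$.
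Via the trace form, the locus $\delta=0$ is the union of the conormal bundles of the cells $S_z$.
Over $S_w$ the scheme $X$ is a vector bundle with fiber $\fb^-\cap w\fb w^{-1}$.
Let $X_w$ be the closure of this bundle; it has relative dimension $d+n$ over $\cO$.
Where $\delta$ is regular, $X_w$ consists of the pairs $(u\delta u^{-1},uwB)$ with $u\in U^-$.
In particular $Y_w(\bb)$ is the flat closure of the smooth fiber of $X_{w,E}$ over $\delta=p\bb$.

\begin{lemma}\label{lem:cycle}
We have $[Y_w(\bb)_\F]=\sum_zc_{w,z}[\Lambda_z]$.
\end{lemma}
\begin{proof}
In characteristic zero, the intersection cycle of $X_w$ with $\delta=0$ is $\CC(\Delta_w)$.
This is a case of Ginzburg's formula for the characteristic cycle of the extension across a divisor \cite[Theorem 3.2]{Ginzburg}; see also \cite[\S2.4]{BHS}.

If $\Lambda_z\not\subset X_w$, its coefficient is zero on both sides.
Otherwise the local ring of $X_w$ at the generic point of $\Lambda_z$ has dimension $n+1$, and
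\[
(\delta_1,\dots,\delta_n,\varpi)\qquad\text{and}\qquad(\delta_1-pb_1,\dots,\delta_n-pb_n,\varpi)
\]
are systems of parameters generating the same ideal.
We compute its Samuel multiplicity by the associativity formula, cutting by $\varpi$ last.
The first system gives the coefficient of $\Lambda_z$ in $\mathrm{sp}\,\CC(\Delta_w)$.
The second gives its coefficient in $[Y_w(\bb)_\F]$.
\end{proof}

\subsection{Connectedness}

Let $Y_w^y(\bb)$ be the affine open part of $Y_w(\bb)$ lying over $\cB_y$.
It is nonempty exactly when $w\leq y$.
A contracting torus action is used in \cite[\S3]{MLM} to prove a unibranch property in equal characteristic.
The next lemma uses such an action directly in mixed characteristic.

\begin{lemma}\label{lem:connected}
Let $w\leq y$.
The rigid generic fiber of the $p$-adic completion of $Y^y_w(\bb)$ is smooth of dimension $d$ and geometrically connected.
So is the tube of the point $(0,yB)$.
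\end{lemma}
\begin{proof}
Let $U^\circ=\{u\in U^-\mid uwB\in\cB_y\}$.
This is a smooth affine $\cO$-scheme with geometrically integral fibers.
The map $(u,t)\mapsto(u\,t\bb\,u^{-1},uwB,t)$ is a closed immersion of $U^\circ\times\mathbb G_m$ into $\fb^-\times\cB_y\times\mathbb G_m$.
Let $\Spec S$ be the closure of its image in $\fb^-\times\cB_y\times\mathbb A^1$.
The fiber at $t=1$ is $U^\circ$, and the fiber at $t=p$ has the same generic fiber as $Y^y_w(\bb)$.
This gives the smoothness and the dimension.

Choose a cocharacter $\gamma$ of $T$ contracting $\cB_y$ to $yB$, and a large integer $k$.
The action
\[
c\cdot(N,gB,t)=\big(c^k\gamma(c)N\gamma(c)^{-1},\ \gamma(c)gB,\ c^kt\big)
\]
makes $S$ a nonnegatively graded ring with $S_0=\cO$.
The support of $S/(\varpi,t)$ lies in $\bigcup_z\Lambda_z$, which has dimension $d$.
We can therefore choose homogeneous $h_1,\dots,h_d\in S$ of positive degree such that $\varpi,t,h_1,\dots,h_d$ vanish simultaneously only at $(0,yB,0)$.
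By Nakayama's lemma, $S$ is finite over $\cO[t,h_1,\dots,h_d]$.
In particular $h:U^\circ\to\mathbb A^d$ is finite, and it is flat and surjective over $E$.

An $\ovl E$-point of $\Spec S$ with $t=p$ is integral exactly when all $|h_i|\leq1$.
It reduces to $(0,yB)$ exactly when all $|h_i|<1$.
Acting by $c=p^{-1/k}$, we identify our two spaces, after extension of scalars, with the preimages under $h$ of the closed and the open polydisc of radii $|p|^{-\deg(h_i)/k}>1$.

Let $\mathbb D$ be a closed polydisc containing the closed unit polydisc $\mathbb D_1$.
Since $h$ is finite and flat, each connected component of $h^{-1}(\mathbb D)$ maps onto $\mathbb D$, and so meets $h^{-1}(\mathbb D_1)$.
But $h^{-1}(\mathbb D_1)$ is the generic fiber of the $p$-adic completion of $U^\circ$, which is geometrically connected.
Hence $h^{-1}(\mathbb D)$ is geometrically connected.
The open polydisc is an increasing union of such $\mathbb D$.
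\end{proof}

\section{Finite height and monodromy conditions}

From now on we fix $(s,\mu)$ with $\mu$ an $8n$-deep weight.
For $w,y\in W^\cJ$ let $\cU(w,y)=\Spf R$ be the chart of (F3) for the type $\tau_w$ and the shape $w^{-1}t_\eta y$.
Every $8n$-generic type is $\tau_w$ for a suitable $(s,\mu)$, so no generality is lost.
Let $\ba$ be the tuple attached to $\tau_w$ by (F4), and put $\bb=w\ba w^{-1}$.
Then
\begin{equation}\label{eq:b}
\bb\equiv s^{-1}(\mu+\eta)\pmod\varpi
\end{equation}
independently of $w$.
In this section we work at one embedding and omit it from the notation.

\subsection{The finite height condition}

\begin{lemma}\label{lem:height}
We have $A=g^{-1}q^\eta Vw$, where $g\in yB^-(R)$ and $V\in U^-(R[v])$ satisfies $\deg V_{ik}<i-k$ for $i>k$.
\end{lemma}
\begin{proof}
By (F3)(c) there is $g\in yB^-(R)$ such that $C=gAw^{-1}$ satisfies $Cq^{-\eta}\in1+q^{-1}\Mat_n(R[q^{-1}])$.
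The entries of $C$ are polynomials and $\eta_n=0$, so the last column of $C$ is the last standard basis vector.
Let $C'$ be the upper left block of size $n-1$.
Each $k\times k$ minor of $C'$ is a $(k+1)\times(k+1)$ minor of $C$, and is thus divisible by $q^{k(k+1)/2}$.
It follows that $C'/q$ has polynomial entries and satisfies the same two conditions as $C$, in size $n-1$.
By induction $C=q^\eta V$ with $V\in U^-(R[v])$.
The degree bound follows from $\deg C_{ik}<\eta_k$ for $i\neq k$.
\end{proof}

In particular the points of $\cU(w,y)$ in characteristic zero have Hodge--Tate weights exactly $\eta$.
Thus $\cU(w,y)$ is a $T^\cJ$-torsor over an open substack of $\cX^{\eta,\tau_w}$.

\subsection{The monodromy condition}

Put
\[
u=p^\eta\,V|_{v=0}\,p^{-\eta}\in U^-(R[1/p]),\qquad N=u\,p\bb\,u^{-1}.
\]

\begin{lemma}\label{lem:monodromy}
\begin{enumerate}
\item The matrix $N$ has entries in $R$, and $(N,gB)\in Y^y_w(\bb)(R)$.
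\item Modulo $\varpi$, the coefficients of $V$ are polynomials in the entries of $N$.
These polynomials depend only on $\bb$ modulo $\varpi$, and give $V=1$ when $N=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $M=v\frac{dV}{dv}V^{-1}+V\bb V^{-1}$.
It is lower triangular with diagonal $\bb$.
The degree bounds of Lemma \ref{lem:height} also hold for $V^{-1}$, so $\deg M_{ik}<i-k$ for $i>k$.
We have
\[
g\Big(v\frac{dA}{dv}A^{-1}+A\ba A^{-1}\Big)g^{-1}=\frac vq\,\mathrm{diag}(\eta)+q^\eta Mq^{-\eta},
\]
and for $i>k$ the $(i,k)$ entry of the right side is $q^{k-i}M_{ik}$.
As $q$ is not a zero divisor in $(R/p^n)[\![v]\!]$, (F4) shows that $M_{ik}$ is divisible by $q^{i-k-1}$ modulo $p^n$.
By the degree bound,
\[
M_{ik}\equiv x_{ik}\,q^{i-k-1}\pmod{p^n}
\]
for some $x_{ik}\in R$.
Now $N=p\cdot p^\eta\,M|_{v=0}\,p^{-\eta}$, so
\[
N_{ik}=p^{1-(i-k)}M_{ik}|_{v=0}\in x_{ik}+pR.
\]
Hence $N$ is integral.
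The matrix $A|_{v=0}=g^{-1}u\,p^\eta w$ lies in $B(R[1/p])$ by (F3)(a), so $gB=uwB$ over $R[1/p]$.
Since $R$ is $\cO$-flat, (1) follows.

The $(i,k)$ entry of the identity $v\frac{dV}{dv}+V\bb=MV$ is
\[
\Big(v\frac d{dv}+b_k-b_i\Big)V_{ik}=M_{ik}+\sum_{k<l<i}M_{il}V_{lk}.
\]
By \eqref{eq:b} and the depth of $\mu$, the operator on the left is invertible on polynomials of degree less than $n$.
Also $M_{ik}\equiv N_{ik}v^{i-k-1}$ modulo $\varpi$.
Part (2) follows by induction on $i-k$.
\end{proof}

\section{Deformation rings for shapes in $Wt_\eta W$}

\subsection{Description of the charts}

For $w,y\in W^\cJ$ put
\[
\tld Y(w,y)=\prod_{j\in\cJ}\big\{(N,g)\in\fb^-\times y_jB^-\ \big|\ (N,gB)\in Y_{w_j}(\bb^{(j)})\big\}\cong\prod_{j\in\cJ}\big(Y^{y_j}_{w_j}(\bb^{(j)})\times T\big).
\]

\begin{prop}\label{prop:chart}
If $\cU(w,y)$ is nonempty, then $w\leq y$ and $(N,g)$ defines an isomorphism from $\cU(w,y)$ to the $p$-adic completion of $\tld Y(w,y)$.
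\end{prop}
\begin{proof}
The morphism exists by Lemma \ref{lem:monodromy}(1), and so $w\leq y$.
By Lemmas \ref{lem:height} and \ref{lem:monodromy}(2), the entries of $N$ and $g^{\pm1}$ generate $R/\varpi$.
The morphism is therefore a closed immersion.
Both rigid generic fibers have dimension $f(d+n)$, and that of the target is smooth and connected by Lemma \ref{lem:connected}.
So the generic fibers are equal.
As the target is $\cO$-flat, the morphism is an isomorphism.
\end{proof}

By (F5), the representation attached to an $\ovl\F$-point $(N,g)$ of $\cU(w,y)$ is determined by the matrices
\begin{equation}\label{eq:Frob}
A\,(sw)^{-1}v^{\mu+\eta}=g^{-1}v^\eta\,V(N)\,s^{-1}v^{\mu+\eta},
\end{equation}
where $V(N)$ is given by Lemma \ref{lem:monodromy}(2).
By \eqref{eq:b} the right side does not depend on $w$ or $y$.
This is what allows us to compare different types.

\subsection{Deformation rings and their special fibers}

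We say that a type $\tau(s',\mu'+\eta)$ is \emph{nearby} if $|\langle\mu'-\mu,\alpha^\vee\rangle|\leq2n$ for all roots $\alpha$.
Nearby types are $6n$-generic.

\begin{lemma}\label{lem:elim}
Let $\sigma\in\JH(\sbar(\tau_w))$ be different from all the $\sigma_x$.
Then there is a nearby type $\tau'$ such that $\sigma\in\JH(\sbar(\tau'))$ and $\cX^{\eta,\tau'}$ contains none of the $\rhobar_y$.
In particular $\cC_\sigma$ contains none of the $\rhobar_y$.
\end{lemma}
\begin{proof}
Write $\sigma=F_{(\tld x,\mu+\eta+s\nu)}$ as in Lemma \ref{lem:JH}(1), and let $\theta=\eta-\eta_x-\nu$.
Then $\theta\geq0$, and $\theta\neq0$ because $\sigma\neq\sigma_x$.
Put $\mu'=\mu-s\theta$ and $\tau'=\tau(s,\mu'+\eta)$.
The weight $\nu$ lies in the convex hull of the Weyl orbit of $\eta-\eta_x$, so $\tau'$ is nearby.
The Serre weight $\sigma$ is the weight $\sigma_x$ of the pair $(s,\mu')$, so it occurs in $\sbar(\tau')$ by Lemma \ref{lem:JH}(2).
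Finally $\tld w(\tau')^{-1}\tld w(\rhobar_y)=t_{\eta+\theta}\,y$ and $\eta+\theta\not\leq\eta$.
Hence $\rhobar_y\notin\cX^{\eta,\tau'}$ by (F2).
The last assertion follows from (F1).
\end{proof}

\begin{thm}\label{thm:rings}
Let $w,y,z\in W^\cJ$.
\begin{enumerate}
\item The image of the special fiber of $\cU(z,z)$ is a dense open substack of $\cC_{\sigma_z}$.
\item We have $\rhobar_y\in\cX^{\eta,\tau_w}$ if and only if $w\leq y$.
In that case $\cU(w,y)$ is the $p$-adic completion of $\tld Y(w,y)$, and $R^{\eta,\tau_w}_{\rhobar_y}$ is geometrically integral.
\item If $\rhobar$ has shape $w^{-1}t_\eta y$ with respect to $\tau_w$, then $R^{\eta,\tau_w}_{\rhobar}$ and a completed local ring of $\prod_jY_{w_j}(\bb^{(j)})$ become isomorphic after adjoining formal variables.
\item We have
\[
[\cX^{\eta,\tau_w}_\F]=\sum_zc_{w,z}\,\cC_{\sigma_z}+\cZ',
\]
where $\cZ'$ is effective and its support contains none of the $\rhobar_y$.
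\end{enumerate}
\end{thm}
\begin{proof}
If $\rhobar_y\in\cX^{\eta,\tau_w}$, then its shape is $w^{-1}t_\eta y$ by (F2).
So $\cU(w,y)$ is nonempty, and $w\leq y$ by Proposition \ref{prop:chart}.

By (F2) we have $\rhobar_z\in\cX^{\eta,\tau_z}$, so Proposition \ref{prop:chart} applies to $\cU(z,z)$.
As $\ovl S_z\cap\cB_z=S_z$, Lemma \ref{lem:cycle} shows that the reduced special fiber of $\cU(z,z)$ is the irreducible variety
\[
\tld\Lambda_z=\{(N,g)\mid g\in zB^-,\ (N,gB)\text{ is conormal to }S_z\}.
\]
By (F1) its image is dense and open in $\cC_\sigma$ for some $\sigma\in\JH(\sbar(\tau_z))$, and it contains $\rhobar_z$.
Lemmas \ref{lem:elim} and \ref{lem:JH} give $\sigma=\sigma_x$ with $z\leq x$.
Then $\rhobar_z\in\cC_{\sigma_x}\subset\cX^{\eta,\tau_x}$, so $x\leq z$ by the first paragraph.
This proves (1).

Suppose that $w\leq y$.
Then $\sigma_y\in\JH(\sbar(\tau_w))$, so $\rhobar_y\in\cC_{\sigma_y}\subset\cX^{\eta,\tau_w}$, and Proposition \ref{prop:chart} applies to $\cU(w,y)$.
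By \eqref{eq:Frob} and (F5), $\rhobar_y$ is the image of a point $(0,g)$ with $g\in yT^\cJ$.
The tube of this point is smooth and geometrically connected by Lemma \ref{lem:connected}, so the completed local ring is geometrically integral.
Two versal rings at a point of $\cX^{\eta,\tau_w}$ agree up to formal variables.
This proves (2), and with (F3) it proves (3).

For (4), let $w\leq z$.
By Lemma \ref{lem:cycle}, $\tld\Lambda_z$ is a component of the special fiber of $\cU(w,z)$, of multiplicity $c_{w,z}$.
By \eqref{eq:Frob} its points give the same Galois representations as they do in $\cU(z,z)$, so its image is dense in $\cC_{\sigma_z}$.
Since the chart is smooth over $\cX^{\eta,\tau_w}$, the coefficient of $\cC_{\sigma_z}$ is $c_{w,z}$.
If $w\not\leq z$, both numbers vanish.
The other components contain no $\rhobar_y$, by (F1) and Lemma \ref{lem:elim}.
\end{proof}

\section{Applications}

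\subsection{Breuil--M\'ezard cycles}

A \emph{Breuil--M\'ezard family near $(s,\mu)$} is a collection of effective combinations $\cZ_\sigma$ of the components of the reduced Emerton--Gee stack such that
\begin{equation}\label{eq:BM}
[\cX^{\eta,\tau}_\F]=\sum_\sigma[\sbar(\tau):\sigma]\,\cZ_\sigma
\end{equation}
for all nearby types $\tau$.
The Breuil--M\'ezard conjecture predicts that one always exists.
One does exist if each $\mu_j$ avoids, modulo $p$, a hypersurface that is independent of $p$ \cite[\S8.4]{MLM}.

\begin{thm}\label{thm:BM}
For every Breuil--M\'ezard family near $(s,\mu)$ and every $w\in W^\cJ$,
\[
\cZ_{\sigma_w}=\sum_zm_{w,z}\,\cC_{\sigma_z}+\cZ',
\]
where $\cZ'$ is effective and its support contains none of the $\rhobar_y$.
\end{thm}
\begin{proof}
By effectivity, $\cZ_\sigma$ is supported on $\cX^{\eta,\tau}$ whenever $\tau$ is nearby and $\sigma\in\JH(\sbar(\tau))$.
If $\sigma\in\JH(\sbar(\tau_w))$ is not one of the $\sigma_x$, Lemma \ref{lem:elim} shows that $\cZ_\sigma$ avoids $\rhobar_z$, and so does not involve $\cC_{\sigma_z}$.
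Let $m'_{x,z}$ be the coefficient of $\cC_{\sigma_z}$ in $\cZ_{\sigma_x}$.
By Theorem \ref{thm:rings}(4) and Lemma \ref{lem:JH}(2), the coefficient of $\cC_{\sigma_z}$ in \eqref{eq:BM} for $\tau_w$ gives
\[
c_{w,z}=\sum_x[\Delta_w:\IC_x]\,m'_{x,z}.
\]
The matrix $([\Delta_w:\IC_x])$ is unitriangular, so $m'=m$ by \eqref{eq:c}.
The assertion on $\cZ'$ follows from Theorem \ref{thm:rings}(4), because $\cZ_{\sigma_w}$ is supported on $\cX^{\eta,\tau_w}$.
\end{proof}

\begin{cor}\label{cor:reducible}
Let $K=\Qp$, and let $w$ have a pattern equal to $w^\circ$.
If $\sigma=F_{(\tld w,\omega)}$ is $9n$-deep, $s\in W$ and $\mu=\omega-\eta-s(\eta-\eta_w)$, then $\cZ_\sigma$ is reducible in every Breuil--M\'ezard family near $(s,\mu)$.
The proportion of restricted alcoves to which this applies is positive for $n\geq8$ and tends to $1$ as $n\to\infty$.
\end{cor}
\begin{proof}
The weight $\mu$ is $8n$-deep and $\sigma=\sigma_w$.
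Apply Theorem \ref{thm:BM}, Lemma \ref{lem:KS} and the count following that lemma.
\end{proof}

\subsection{Patched modules}\label{subsec:patching}

We work in the setting of \cite[\S5]{EG14}.
Let $F/F^+$ be a CM extension which is unramified at all finite places, with $[F^+:\Q]$ divisible by $4$.
Assume that the places of $F^+$ above $p$ are unramified over $\Q$ and split in $F$.
Let $G/F^+$ be a definite unitary group of rank $n$ which splits over $F$ and is quasi-split at all finite places.
Let $\rbar:G_{F^+}\to\mathcal G_n(\F)$, with $\mathcal G_n$ as in \cite{CHT}, be automorphic and such that
\begin{itemize}
\item $\rbar$ is unramified outside $p$;
\item $\rbar(G_{F(\zeta_p)})$ is adequate; and
\item the fixed field of $\ker(\mathrm{ad}\,\rbar|_{G_F})$ does not contain $\zeta_p$.
\end{itemize}
The tame level is hyperspecial away from the usual auxiliary place, at which all lifts of $\rbar$ are unramified.
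Let $W(\rbar)$ be the set of modular weights at this level.
Now $\cJ$ is the set of all embeddings of $F^+$ into $E$, and types, weights and stacks are products over the places $v\mid p$.
The preceding results apply factor by factor.

Taylor--Wiles--Kisin patching (\cite[\S5]{EG14}, \cite{CEGGPS}) gives a power series ring $R_\infty$ over the completed tensor product of the framed deformation rings at the places above $p$, and an exact functor $M_\infty$ with values in finite $R_\infty$-modules.
It is a weak patching functor, which we normalize as in \cite[\S6.2]{MLM}.
Let $R_\infty(\tau)$ be the quotient of $R_\infty$ of type $(\eta,\tau)$, and let $M_\infty(\tau)$ be the value of $M_\infty$ on a lattice in $\sigma(\tau)$.
For generic $\tau$ the following properties hold.
\begin{enumerate}
\item[(P1)] $M_\infty(\sigma)\neq0$ if and only if $\sigma\in W(\rbar)$.
\item[(P2)] $M_\infty(\tau)$ is zero or maximal Cohen--Macaulay over $R_\infty(\tau)$.
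A component of $\Spec R_\infty(\tau)$ lies in its support if and only if $\rbar$ has an automorphic lift which is unramified outside $p$ and lies on that component at $p$.
\item[(P3)] The generic rank of $M_\infty(\tau)$ on a component of its support is an integer $e\geq1$ which depends neither on $\tau$ nor on the component.
(This is where the minimality of the level is used.)
\end{enumerate}

The rings $R_\infty(\tau_w)$ need not be known to be domains for our purposes: it is enough to know this at the semisimplification.
The reason is the change of lattice in the proof of \cite[Lemma 1.4.1]{BLGGT}.
As in that paper, we write $\rho\sim\rho'$ if two potentially crystalline representations over $\ovl\Z_p$ lie on the same geometric component of a deformation ring.

\begin{lemma}\label{lem:lattice}
Let $\rhobar$ be a representation of $G_K$ such that $R^{\eta,\tau}_{\rhobar^{\semis}}$ is geometrically integral.
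If $\rho_1$ and $\rho_2$ are lifts of $\rhobar$ of type $(\eta,\tau)$, then $\rho_1|_{G_{K'}}\sim\rho_2|_{G_{K'}}$ for some finite extension $K'/K$.
\end{lemma}
\begin{proof}
In a suitable basis $\rhobar$ is block upper triangular with irreducible diagonal blocks.
Conjugating $\rho_i$ by a diagonal matrix $h$ of small fractional powers of $p$ gives a lift $\rho_i'$ of $\rhobar^{\semis}$.
By hypothesis $\rho_1'\sim\rho_2'$.
Choose $K'$ such that each $\rho_i|_{G_{K'}}$ is crystalline and trivial modulo a large power of $p$.
Its conjugates by the diagonal matrices in a closed polyannulus containing $1$ and $h$ form a connected family of crystalline lifts of the trivial representation.
Thus $\rho_i|_{G_{K'}}\sim\rho'_i|_{G_{K'}}$.
The relation $\sim$ is transitive and is preserved by restriction \cite[\S1.4]{BLGGT}.
\end{proof}

\begin{prop}\label{prop:support}
Suppose that $R^{\eta,\tau_v}_{\rbar_v^{\semis}}$ is geometrically integral for all $v\mid p$, and that $M_\infty(\tau)\neq0$.
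Then $M_\infty(\tau)$ is supported on all of $\Spec R_\infty(\tau)$.
\end{prop}
\begin{proof}
We use the method of Khare and Wintenberger, in the form given in \cite{BLGGT}.
Enlarge $E$ so that all components are geometrically irreducible.
Choose a component $C_v$ of $\Spec R^{\eta,\tau_v}_{\rbar_v}$ for each $v\mid p$.
By (P2) there is an automorphic lift $r_0$ of type $(\eta,\tau)$, unramified outside $p$.
By Lemma \ref{lem:lattice} and \cite[Lemma 4.1.2]{CHT} there is a solvable Galois CM extension $L/F$, linearly disjoint from $\ovl F^{\ker\rbar}(\zeta_p)$, such that at each place of $L$ above $v$ the points of $C_v$ restrict to the component containing $r_0$.

Let $R_F$ be the ring of polarized deformations of $\rbar$ which have the multiplier of $r_0$, are unramified outside $p$, and lie on the $C_v$.
Let $R_L$ be the analogous ring over $L$, defined by the components containing $r_0|_{G_L}$.
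Then $R_L$ is finite over $\cO$ \cite[Theorem 2.3.2]{BLGGT}, the ring $R_F$ is finite over $R_L$ \cite[Lemma 1.2.3]{BLGGT}, and $\dim R_F\geq1$ \cite[Proposition 1.5.1]{BLGGT}.
So $R_F$ has a $\ovl\Q_p$-point $r$.
At every finite place of $L$ the representations $r$ and $r_0$ lie on the same component.
Hence $r|_{G_L}$ is automorphic by Thorne's minimal lifting theorem \cite[Theorem 2.3.1]{BLGGT}, and $r$ is automorphic by solvable descent \cite[Lemma 2.2.2]{BLGGT}.
By (P2) the component given by the $C_v$ lies in the support.
\end{proof}

Let $Z(\cdot)$ denote the cycle of a module, in the dimension of the rings $R_\infty(\tau)/\varpi$.
Let $\cC_\sigma(\rbar_p)$ be the pullback of $\cC_\sigma$ to $\Spec R_\infty$.
It is an effective cycle, and is nonzero exactly when $\sigma\in W^g(\rbar_p)$.

We need two facts on extremal weights (\cite[\S\S3.7, 5.4]{OBW}; see also \cite[\S\S6.1--6.2]{CL1}).
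If $\rbar_p\in\cC_{\sigma_z}$ has the maximal shape $z^{-1}t_\eta z$ with respect to $\tau_z$, then $\rhobar_z$ is a specialization of $\rbar_p$ and $\sigma_z$ is an extremal weight of $\rbar_p$.
If $\rbar_p$ is $6(n-1)$-generic and a weak patching functor is nonzero on one extremal weight, then it is nonzero on all of them.

\begin{thm}\label{thm:global}
Suppose that $\rbar_p^{\semis}=\rhobar_y$ for some $y\in W^\cJ$, and that $W(\rbar)$ contains an extremal weight of $\rbar_p$.
Then for every $w\in W^\cJ$,
\[
Z(M_\infty(\sigma_w))=e\sum_zm_{w,z}\,\cC_{\sigma_z}(\rbar_p).
\]
In particular $\sigma_w\in W(\rbar)$ if and only if $\sigma_z\in W^g(\rbar_p)$ for some $z$ with $m_{w,z}>0$.
\end{thm}
\begin{proof}
\emph{Step 1: every modular constituent of $\sbar(\tau_w)$ is $\sigma_x$ for some $x$ with $w\leq x\leq y$.}
Suppose that $\sigma\in W(\rbar)$ occurs in $\sbar(\tau')$, with $\tau'$ nearby.
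Then $M_\infty(\tau')\neq0$ by exactness, so $\cX^{\eta,\tau'}$ contains $\rbar_p$ and hence $\rhobar_y$.
By Lemmas \ref{lem:elim} and \ref{lem:JH}, a modular constituent of $\sbar(\tau_w)$ is therefore $\sigma_x$ with $w\leq x$.
Taking $\tau'=\tau_x$ gives $x\leq y$, by Theorem \ref{thm:rings}(2).
This step does not use the hypothesis on extremal weights.

\emph{Step 2: $M_\infty(\tau_w)$ is supported on all of $\Spec R_\infty(\tau_w)$.}
We may assume that $\rbar_p\in\cX^{\eta,\tau_w}$.
The image of $\cU(w,y)$ is open and contains $\rhobar_y$, so it contains $\rbar_p$.
Let $(N,g)$ be a point above $\rbar_p$, and let $z\geq w$ be such that $gB\in S_z$.
Write $g=g'u$ with $g'\in zB^-$ and $u\in U$.
Then $(N,g')\in\tld\Lambda_z$, and by \eqref{eq:Frob} and (F5) this point of $\cU(z,z)$ also maps to $\rbar_p$.
So $\rbar_p\in\cC_{\sigma_z}$, and by (F3) its shape with respect to $\tau_z$ is the maximal element $z^{-1}t_\eta z$.
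Thus $\sigma_z$ is extremal, and hence modular.
It occurs in $\sbar(\tau_w)$, so $M_\infty(\tau_w)\neq0$.
Now apply Theorem \ref{thm:rings}(2) and Proposition \ref{prop:support}.

\emph{Step 3: comparison of cycles.}
By Step 2 and (P3) we have $Z(M_\infty(\tau_w)/\varpi)=e\,Z(R_\infty(\tau_w)/\varpi)$.
We expand the left side using Step 1 and Lemma \ref{lem:JH}(2), and the right side using Theorem \ref{thm:rings}(4).
A component which does not contain $\rhobar_y$ does not contain $\rbar_p$, so
\[
\sum_x[\Delta_w:\IC_x]\,Z(M_\infty(\sigma_x))=e\sum_zc_{w,z}\,\cC_{\sigma_z}(\rbar_p)
\]
for all $w$.
The theorem follows from \eqref{eq:c} by inverting a unitriangular matrix.
\end{proof}

\subsection{Modular weights which are not geometric}

\begin{thm}\label{thm:nongeom}
Let $K=\Qp$, let $z\in W$, and let $\sigma=F_{(\tld z,\omega)}$ be $9n$-deep.
There are a dense open substack $\cV\subset\cC_\sigma$ and a set $\Sigma$ of at least $2^{k(z)}$ Serre weights, containing $\sigma$, such that the following holds for every $\rhobar\in\cV(\ovl\F)$.
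\begin{enumerate}
\item The representation $\rhobar$ is a successive extension of characters, and $W^g(\rhobar)=\{\sigma\}$.
\item There are $F$ and $\rbar$ as in \S\ref{subsec:patching}, with $p$ totally split in $F$, such that $\rbar_v\cong\rhobar$ for all $v\mid p$ and $\bigotimes_{v\mid p}\sigma\in W(\rbar)$.
\item For every such $\rbar$, the set $W(\rbar)$ contains $\bigotimes_{v\mid p}\sigma'_v$ for all choices of $\sigma'_v\in\Sigma$.
\end{enumerate}
\end{thm}
\begin{proof}
Take $s=z^{-1}$ and $\mu=\omega-\eta-s(\eta-\eta_z)$.
Then $\mu$ is $8n$-deep and $\sigma=\sigma_z$.
Let $\Sigma=\{\sigma_w\mid m_{w,z}>0\}$.
It has at least $2^{k(z)}$ elements by Lemmas \ref{lem:KS} and \ref{lem:JH}(2).
Let $\cV$ be the image of $\tld\Lambda_z$, with the other components of $\cX_n$ removed.
It is dense and open in $\cC_\sigma$ by Theorem \ref{thm:rings}(1), and its points have $\sigma$ as their only geometric weight.

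Let $\rhobar\in\cV$ be the image of $(N,g)\in\tld\Lambda_z$.
As $g\in zB^-$ and $gB\in S_z$, we have $g\in B^-z$.
Since $s^{-1}=z$, the matrix \eqref{eq:Frob} lies in $z^{-1}B^-z$, and its diagonal is $Dz^{-1}v^\eta s^{-1}v^{\mu+\eta}$ for some $D\in T(\ovl\F)$.
The group $G_{K_\infty}$ surjects onto the tame quotient of $G_K$, so (F5) gives $\rhobar^{\semis}=\rhobar_z$, a sum of characters.
This proves (1).

The representation $\rhobar$ has a lift of type $(\eta,\tau_z)$.
After a change of lattice this is a lift of $\rhobar_z$, so it is potentially diagonalizable by (F2) and \cite[Lemma 1.4.1]{BLGGT}.
By \cite[Appendix A]{EG14} there are $F$ and $\rbar$ as in \S\ref{subsec:patching}, with $p$ totally split and all $\rbar_v\cong\rhobar$, such that $\rbar$ has a potentially diagonalizable automorphic lift.
By \cite[Theorem 4.4.1]{BLGGT}, $\rbar$ then has an automorphic lift which is unramified outside $p$ and has type $(\eta,\tau_z)$ at every $v\mid p$.
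So some constituent of $\bigotimes_v\sbar(\tau_z)$ is modular.
By Step 1 of the proof of Theorem \ref{thm:global}, it is $\bigotimes_v\sigma$.
This proves (2).

The weight $\bigotimes_v\sigma$ is extremal, since $\rhobar$ comes from $\cU(z,z)$.
Part (3) now follows from Theorem \ref{thm:global}.
\end{proof}

Theorem \ref{thm:intro:nongeom} follows from this and the count at the end of \S\ref{subsec:CC}.

\begin{exam}\label{ex:eight}
Let $n=8$, $z=z^\circ$ and $w=w^\circ$.
Then $\eta_z=(2,2,1,1,1,1,0,0)$ and $\eta_w=(3,3,2,2,1,1,0,0)$.
Choose $h\in\Z^8$ such that each term of the sequence
\[
h_7,\quad h_8,\quad h_3-p,\quad h_4-p,\quad h_5-p,\quad h_6-p,\quad h_1-2p,\quad h_2-2p,\quad h_7-p
\]
exceeds the next by more than $72$.
This is possible for every prime $p\geq587$.
In the proof of Theorem \ref{thm:nongeom} with $\sigma_z=F(h-\eta)$, formula \eqref{eq:family} gives $\sigma_w=F(h'-\eta)$, where
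\[
h'=(h_3+2p-1,\ h_1+p-1,\ h_7+2p,\ h_5+p,\ h_4-1,\ h_2-p-1,\ h_8,\ h_6-p).
\]
A general point $\rhobar$ of $\cC_{F(h-\eta)}$ lies on no other component of the Emerton--Gee stack.
Yet every globalization of $\rhobar$ as in Theorem \ref{thm:nongeom}(2) is also modular of weight $\bigotimes_{v\mid p}F(h'-\eta)$.
\end{exam}

\end{document}
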